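\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LLL}{\mathcal L^m}
\newcommand{\HHH}{\dot{\mathcal H}^{s_c}}
\newcommand{\NNN}{\mathcal N}
\newcommand{\TTT}{\mathcal T}
\newcommand{\EEE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title[Scattering of global radial solutions]{Scattering of all global radial solutions for the focusing wave equation on $\R^3$ with a large power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study radial solutions of the focusing energy-supercritical wave equation on $\R^3$. We prove that if the power is large enough, every global solution with initial data in the critical space scatters. No bound on the solution is assumed. The main step is a universal, scale-invariant pointwise estimate, valid for all radial solutions.
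\end{abstract}

\maketitle

\section{Introduction}

Let $m>2$ be a real number. Consider the focusing, energy-supercritical wave equation
\begin{equation}\label{NLW}
\begin{cases}
(\partial_t^2-\Delta)u=|u|^{2m}u,\quad x\in\R^3,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{cases}
\end{equation}
with real, radial initial data. It is invariant under the scaling $u\mapsto\lambda^{1/m}u(\lambda t,\lambda x)$. It is locally well-posed in the critical Sobolev space $\HHH=\dot H^{s_c}\times\dot H^{s_c-1}$, $s_c=\frac32-\frac1m$. For radial data, it is also well-posed in the larger critical space $\LLL$ of \cite{DR17,DY18}, the closure of radial test functions for the norm
$$\|(u_0,u_1)\|_{\LLL}=\Big(\int_0^\infty |r\partial_ru_0|^m+|ru_1|^m\,dr\Big)^{1/m}.$$
We denote by $T_+(u)$ the maximal positive time of existence. Small solutions scatter, and the ODE $y''=|y|^{2m}y$ provides solutions with $T_+<\infty$. The following is known about large global solutions.
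\begin{itemize}
\item Outside a ball, with Dirichlet boundary condition and $m$ an integer, Duyckaerts and Yang \cite{DY21} proved that every global radial solution decouples into a linear wave and one of the stationary solutions $0$, $\pm Q_k$, $k\ge0$. The obstacle removes the origin, which is the only point where a radial solution feels the supercriticality.
\item On $\R^3$, the classification results are conditional. Duyckaerts, Kenig and Merle \cite{DKM14} proved that radial solutions that are bounded in $\HHH$ scatter. By \cite{DR17,DY18}, it is enough to have a bound in $\LLL$ along a sequence of times tending to $T_+$.
\item Some decay of the data is needed. There are smooth stationary solutions of size $|x|^{-1/m}$ at infinity \cite{JL73}, which barely fail to be in $\LLL$. See \cite{KS17} for other global nonscattering solutions with slow decay.
\end{itemize}
Besides scattering and finite time blow-up, this leaves a third possibility on $\R^3$: a global solution whose critical norm tends to infinity. Whether such solutions exist is stated as an open problem in \cite{DR17} and \cite{DY18}, and the second article suggests that they do not. The difficulty is that an arbitrarily small amount of energy, concentrated at the origin, can carry an arbitrarily large critical norm.

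We settle this problem for large powers. This gives the counterpart, without the obstacle, of the classification of \cite{DY21}.

\begin{theorem}\label{T:main}
There exists $m_0>2$ with the following property. Let $m\ge m_0$, and let $u$ be a solution of \eqref{NLW} with data in $\LLL$ such that $T_+(u)=+\infty$. Then $u$ scatters: there is a solution $u_L$ of the linear wave equation such that
$$\lim_{t\to+\infty}\|\vec u(t)-\vec u_L(t)\|_{\LLL}=0.$$
The same holds for radial solutions in $\HHH$, with convergence in $\HHH$, and for negative times.
\end{theorem}

Theorem \ref{T:main} follows from the next two results. The first one is the core of the paper. It is an a priori estimate whose constant does not depend on the solution.

\begin{theorem}\label{T:universal}
Let $m\ge m_0$, and let $u$ be a radial solution of the equation in \eqref{NLW}, with values in $\LLL$, on a time interval $I$. Then
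\begin{equation}\label{universal}
|u(t,x)|\le \frac{2}{|x|^{1/m}}\qquad\text{whenever }\ [t-|x|,t+|x|]\subset I.
\end{equation}
\end{theorem}

The second one holds in the whole supercritical range.

\begin{theorem}\label{T:criterion}
Let $m>2$, and let $u$ be a solution of \eqref{NLW} with data in $\LLL$ such that $T_+(u)=+\infty$ and
\begin{equation}\label{typeI}
C_*:=\sup_{0<|x|\le t}|x|^{1/m}|u(t,x)|<\infty.
\end{equation}
Then $u$ scatters in $\LLL$ for positive times.
\end{theorem}

\begin{remark}
The number $m_0$ is effective, but it is large and we have not tried to optimize it. We do not prove Theorem \ref{T:main} for $2<m<m_0$. In this range, Theorem \ref{T:criterion} reduces the problem to the bound \eqref{typeI}.
\end{remark}

\begin{remark}
Theorem \ref{T:universal} has no analog outside a ball. The solutions $Q_k$ are rescaled pieces of a singular stationary solution $Z$, and $r^{1/m}Z$ is unbounded at the origin (see Proposition \ref{P:rigidity}). Thus $\sup r^{1/m}|Q_k|\to\infty$ as $k\to\infty$.
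\end{remark}

Our results also give information on the threshold for scattering.

\begin{corollary}\label{C:threshold}
Let $m\ge m_0$. The set $\mathcal G$ of data in $\LLL$ such that $T_+=+\infty$ is open. Its boundary is not empty. Any solution with data in $\partial\mathcal G$ blows up in finite positive time, and satisfies $|u(t,x)|\le 2|x|^{-1/m}$ for $0<|x|\le t<T_+(u)$.
\end{corollary}

Finite time blow-up at the threshold was observed numerically, for $m=3$, by Bizo\'n, Chmaj and Tabor \cite{BCT04}. Outside a ball the picture is different, since the threshold contains the global solutions that scatter to $Q_0$ \cite{BM19,DY24}.

To prove Theorem \ref{T:universal}, we exchange the roles of $t$ and $r$, and solve the equation outward from the axis. In this direction the equation for $v=ru$ is defocusing, and its energy is nonincreasing. This is not enough. The energy density would have to decay like $r^{-2/m}$, and for linear waves it does not decay at all. We therefore remove at each scale a linear wave of very small amplitude, whose energy we never estimate. We then show that the remainder either has an energy below a fixed constant, or loses a definite amount of energy through the nonlinearity. For large $m$, this loss beats the factor due to scaling. The key tool is a weighted identity that controls the nonlinear term along \emph{every} light ray by the energy in an adjacent window of length $2r/m$.

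To prove Theorem \ref{T:criterion}, we select with the Hardy--Littlewood maximal inequality a late time near which the radiation is small at all scales. A rigidity result then shows that the solution is small outside the light cone with vertex at this time.

Several of the ingredients have a history. Exchanging time and space is classical in one dimension (see e.g. \cite{Z93}). The unweighted identity \eqref{null} is a version of the inward and outward energy laws used by Shen \cite{Shen18} for the defocusing equation. The removal of high frequencies is in the spirit of Bourgain's method \cite{B98}, and the large power regime was studied by Tao \cite{T09} for the one-dimensional defocusing equation. Proposition \ref{P:rigidity} is a variant of the rigidity results of \cite{DKM14,DY21}, and Lemma \ref{L:large} uses Levine's concavity argument \cite{L74}, as does \cite{DY21}. For the supercritical heat equation, analogs of our statements are known by parabolic methods, see \cite{CFG08,MM09,So17}.

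Section \ref{S:prelim} contains the Cauchy theory and a scattering criterion. Theorem \ref{T:universal} is proved in Section \ref{S:universal}, and Theorems \ref{T:criterion} and \ref{T:main} in Section \ref{S:global}. Corollary \ref{C:threshold} is proved in Section \ref{S:further}.

\subsection*{Notations}
We let $\kappa=1/m\in(0,\frac12)$ and $\vec u=(u,\partial_tu)$. Radial functions are viewed as even functions of $r\in\R$. The uncentered Hardy--Littlewood maximal function of $G$ on $\R$ is denoted by $MG$, and the weak $L^m(\R)$ norm by $\|G\|_{m,\infty}$. For a function $v(t,r)$ we let
$$v_\lambda(t,r)=\lambda^{\kappa-1}v(\lambda t,\lambda r).$$
The constants implied by $\lesssim$ may depend on $m$.

\section{Preliminaries}\label{S:prelim}

\subsection{The Cauchy theory in $\LLL$}
For a time interval $I$, let
$$\|u\|_{S(I)}=\Big(\int_I\Big(\int_0^\infty|u|^{(2m+1)m}r^m\,dr\Big)^{\frac1m}dt\Big)^{\frac1{2m+1}}.$$
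We recall the following from \cite[Theorems 1--3 and Section 2]{DY18}.

\begin{proposition}\label{P:Cauchy}
Let $m>2$.
\begin{enumerate}
\item[(a)] The radial subspace of $\HHH$ is continuously embedded in $\LLL$.
\item[(b)] If $u$ is radial and $(\partial_t^2-\Delta)u=f$ on $I\ni0$, then
$$\sup_I\|\vec u(t)\|_{\LLL}+\|u\|_{S(I)}+\|u\|_{L^{4m}(I\times\R^3)}\lesssim\|\vec u(0)\|_{\LLL}+\|rf\|_{L^1(I,L^m(dr))}.$$
\item[(c)] For any data in $\LLL$, \eqref{NLW} has a unique maximal solution such that $\vec u$ is continuous in $\LLL$ and $u\in S(J)$ for all compact subintervals $J$ of the interval of existence. If $T_+<\infty$, then $\|u\|_{S([0,T_+))}=\infty$ and $\|\vec u(t)\|_{\LLL}\to\infty$ as $t\to T_+$.
\end{enumerate}
\end{proposition}

The usual perturbation argument based on (b) gives the following stability property. If $u\in S([0,T))$, $T\le\infty$, then the solutions with nearby data are defined on $[0,T)$, and are close to $u$ in $S([0,T))$ and in $L^\infty([0,T),\LLL)$.

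\subsection{Reduction to one dimension}
Let $u$ be a solution and $v=ru$, which is odd in $r$. Set
$$N(r,v)=\frac{|v|^{2m}v}{|r|^{2m}},\qquad F(r,v)=\frac{|v|^{2m+2}}{(2m+2)|r|^{2m}},\qquad \NNN(t,r)=N(r,v(t,r)).$$
Then $\partial_t^2v-\partial_r^2v=\NNN$, and $\NNN\in L^1(J,L^m(\R))$ for compact $J$. This equation is invariant under $v\mapsto v_\lambda$. Let
$$a(t,\sigma)=(\partial_rv+\partial_tv)(t,\sigma-t),\qquad \TTT G(t,r)=\frac1{2r}\int_{t-r}^{t+r}G(\sigma)\,d\sigma.$$
The norm $\|a(t)\|_{L^m(\R)}$ is equivalent to $\|\vec u(t)\|_{\LLL}$, and the linear waves with data in $\LLL$ are the functions $\TTT G$, $G\in L^m(\R)$ (see \cite[Section 2]{DY18}). Since $v$ and $\partial_tv$ are odd,
\begin{equation}\label{rep}
u(t,r)=\frac1{2r}\int_{t-r}^{t+r}a(t,\sigma)\,d\sigma,\qquad a(t,\sigma)=a(s,\sigma)+\int_s^t\NNN(\tau,\sigma-\tau)\,d\tau.
\end{equation}
By H\"older's inequality, $|r|^\kappa u$ is continuous, and tends to $0$ as $r\to0$ and as $r\to\infty$, locally uniformly in $t$. We have $(\partial_r\pm\partial_t)v(t,r)=a(t,t\pm r)$. In particular these derivatives have traces on every line $\{r=\rho\}$, and for $0<r<\rho$,
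\begin{equation}\label{char}
(\partial_r\pm\partial_t)v(t,r)=(\partial_r\pm\partial_t)v\big(t\mp(\rho-r),\rho\big)+\int_r^\rho\NNN\big(t\mp(s-r),s\big)\,ds,
\end{equation}
as long as the times involved are in the interval of existence.

\subsection{A scattering criterion}
For a set $D$ in the $(t,r)$ plane, we let
$$n_D(\sigma)=\int(\mathbf 1_D|\NNN|)(\tau,\sigma-\tau)\,d\tau.$$
If $D$ is contained in a compact interval of times, then $n_D\in L^m$ by Minkowski's inequality.

\begin{lemma}\label{L:tame}
Let $G\ge0$ and $\theta>0$. If $|u|\le\TTT G$ and $|r|^\kappa|u|\le\theta$ on $D$, then $n_D\lesssim\theta^{2m}MG$.
\end{lemma}

\begin{proof}
On the line $t+r=\sigma$, the point $\sigma$ is an endpoint of the interval defining $\TTT G(t,r)$. Hence $\TTT G(t,r)\le\mu:=MG(\sigma)$. Splitting at $r=(\theta/\mu)^m$, we obtain
$$n_D(\sigma)\le2\int_0^\infty r\min(\mu,\theta r^{-\kappa})^{2m+1}\,dr\lesssim\theta^{2m}\mu.\qedhere$$
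\end{proof}

\begin{lemma}\label{L:cone}
There exists $\eps_1=\eps_1(m)>0$ with the following property. Assume that $T_+(u)=+\infty$ and that, for some $t_0>0$,
$$\|a(0)\|_{L^m(t_0,\infty)}\le\eps_1,\qquad r^\kappa|u(t,r)|\le\eps_1\quad\text{for }t\ge0,\ r\ge|t-t_0|.$$
Then $u\in S([0,\infty))$ and $u$ scatters.
\end{lemma}

\begin{proof}
\emph{Step 1. Smallness inside the cone.} Let $D_T=\{|r|\le t-t_0,\ t\le T\}$ and $\theta(T)=\sup_{D_T}|r|^\kappa|u|$. Then $\theta$ is continuous and $\theta(t_0)=0$.

Let $\sigma>t_0$. For $0\le t\le(\sigma+t_0)/2$, the line $t+r=\sigma$ is in the region $r\ge|t-t_0|$, where $|\NNN|\le\eps_1^{2m+1}r^{-1-\kappa}$, and $r\ge(\sigma-t_0)/2$ on this segment. Afterwards the line stays in the cone. By \eqref{rep}, $|u|\le\TTT G_T$ on $D_T$, where, for some $C=C(m)$,
$$G_T(\sigma)=\mathbf 1_{\sigma>t_0}\Big(|a(0,\sigma)|+C\eps_1^{2m+1}(\sigma-t_0)^{-\kappa}+n_{D_T}(\sigma)\Big).$$
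By Lemma \ref{L:tame} and the boundedness of $M$ on weak $L^m$,
$$\theta(T)\lesssim\|G_T\|_{m,\infty},\qquad \|G_T\|_{m,\infty}\lesssim\eps_1+\theta(T)^{2m}\|G_T\|_{m,\infty}.$$
If $\eps_1$ is small, a continuity argument gives $\theta(T)\lesssim\eps_1$ for all $T$.

\emph{Step 2. Scattering.} We now know that $|r|^\kappa|u|\lesssim\eps_1$ for all $t\ge t_0$ and all $r$. Apply Lemma \ref{L:tame} with $D=[t_0,T]\times\R$ and $G=|a(t_0)|+n_D$. This gives $\|n_D\|_{L^m}\lesssim\eps_1^{2m}(\|a(t_0)\|_{L^m}+\|n_D\|_{L^m})$, so $\|n_D\|_{L^m}$ is bounded independently of $T$. Letting $T\to\infty$, we find $G\in L^m$ such that $|u|\le\TTT G$ for $t\ge t_0$. By Proposition \ref{P:Cauchy}(b), $u\in S([0,\infty))$. Thus $\NNN\in L^1((0,\infty),L^m)$ and $a(t)$ converges in $L^m$, which is the desired scattering.
\end{proof}

\section{The universal bound}\label{S:universal}

In this section $C$ and $c$ denote \emph{absolute} positive constants. We also use a constant $K\ge1$, which is fixed in Step 4 of the proof of Lemma \ref{L:step}. The constants $C,c$ depend neither on $m$ nor on $K$, and $m$ is assumed to be large depending on $K$.

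\subsection{The equation as an evolution in $r$}
We call \emph{free wave} a function $f_+(t+r)+f_-(t-r)$, where $f_\pm'$ are uniformly locally in $L^2$. Given a bounded free wave $h$, consider
\begin{equation}\label{side}
\partial_r^2w-\partial_t^2w=-N(r,w+h),\qquad t\in\R,\ r\ge\rho>0.
\end{equation}
Note that $w$ solves \eqref{side} if and only if $w+h$ solves \eqref{side} with $h=0$. We prescribe $(w,\partial_rw)$ at $r=\rho$, with $w$ bounded and $\partial_tw,\partial_rw$ uniformly locally in $L^2$. D'Alembert's formula and a contraction in the space of bounded continuous functions give a solution, which extends as long as $\sup_t|w|$ stays bounded. Bounded solutions are unique in triangles of determinacy.

We use the coordinates $(\sigma,r)$, where $\sigma=t+r$, and let
$$W(\sigma,r)=w(\sigma-r,r),\qquad A(\sigma,r)=(\partial_rw+\partial_tw)(\sigma-r,r),$$
$$q[w]=\tfrac12A^2+F(r,W).$$
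We write $F$ for $F(r,W)$, and $g$ for $N(r,w+h)-N(r,w)$ in these coordinates. Then
$$\partial_rA=-N(r,W)-g,\qquad \partial_rW=A-2\partial_\sigma W.$$
Since $W\in H^1_{\rm loc}$ is locally bounded and $A$ is locally Lipschitz in $r$, the chain rule gives, in the sense of distributions,
\begin{equation}\label{null}
\partial_rq[w]+2\partial_\sigma F+\frac{2m}{r}F=-Ag.
\end{equation}

\subsection{One-sided averages}
For $\ell>0$ and a uniformly locally integrable $G\ge0$, let
$$P_\ell G(\sigma)=\frac1\ell\int_0^\infty e^{-y/\ell}G(\sigma-y)\,dy,\qquad \|G\|_\ell=\sup_\sigma P_\ell G(\sigma).$$
We have
\begin{equation}\label{P1}
\partial_\sigma P_\ell G=\ell^{-1}(G-P_\ell G).
\end{equation}
It follows that $P_{\ell'}=\big(\frac\ell{\ell'}+(1-\frac\ell{\ell'})P_{\ell'}\big)P_\ell$. Therefore, for $\ell'\ge\ell$ and any interval $J$ with $|J|\ge\ell$,
\begin{equation}\label{P2}
\|G\|_{\ell'}\le\|G\|_\ell,\qquad \int_JG\le C|J|\,\|G\|_\ell.
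\end{equation}
Let $\check w(t,r)=w(-t,r)$, and define
$$\EEE(w,r)=\max\Big(\big\|q[w](\cdot,r)\big\|_{2r/m},\ \big\|q[\check w](\cdot,r)\big\|_{2r/m}\Big).$$
This quantity depends only on $(w,\partial_rw)(\cdot,r)$, and $\EEE(w_\lambda,r)=\lambda^{2\kappa}\EEE(w,\lambda r)$.

\begin{lemma}\label{L:Sobolev}
If $r\ge1$ and $\EEE(w,r)\le2K$, then $\sup_t|w(t,r)/r|^{m+2}\le CKm/r$.
\end{lemma}

\begin{proof}
Let $U=w/r$, and let $J$ be a time interval of length $\ell=2r/m$. By \eqref{P2},
$$\int_J(\partial_tw)^2\,dt\le CK\ell,\qquad\int_J|U|^{2m+2}\,dt\le CKm\ell r^{-2}.$$
The second bound gives $\min_J|U|^{m+2}\le(CKmr^{-2})^{\frac{m+2}{2m+2}}\le CKm/r$. The oscillation of $|U|^{m+2}$ on $J$ is at most
$$\frac{m+2}r\int_J|U|^{m+1}|\partial_tw|\,dt\le CKm^{3/2}\ell r^{-2}\le CKm^{1/2}/r.\qedhere$$
\end{proof}

\subsection{From one scale to the next}
Let
$$\eta=m^{-8},\qquad R=m^{10},\qquad L=\log m.$$

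\begin{lemma}\label{L:step}
There exist $K\ge1$ and $m_0$ such that the following holds for $m\ge m_0$. Let $h$ be a free wave with $|h|\le\eta$, and let $w$ be the solution of \eqref{side} with data at $r=1$ such that $\EEE(w,1)\le K$. Then $w$ is defined for $1\le r\le R$, where it satisfies $|w|\le m^{\frac2{m+2}}r$. Furthermore, there is a free wave $h'$ such that
$$|h'|\le m,\qquad \EEE(w-h',R)\le KR^{-2\kappa}.$$
\end{lemma}

\begin{proof}
The assumptions are invariant under $t\mapsto-t$, so every estimate on $w$ below also holds for $\check w$.

\emph{Step 1: the weighted inequality.} Let $b(r)=(m^2/r)^{\frac1{m+2}}$. On $[1,R]$ we have $\frac12\le b\le2$ and $b^{2m}\le m^4r^{-3/2}$. By Lemma \ref{L:Sobolev}, $\sup_t|w(t,1)|<b(1)$. Assume that $|w|\le rb(r)$ for $1\le r\le\rho_*$, where $\rho_*\le R$. In this range,
\begin{equation}\label{g}
|g|\le(2m+1)(b+\eta)^{2m}\eta\le Cm^{-3}r^{-3/2}.
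\end{equation}
Fix $\rho\in[1,\rho_*]$ and let $\ell=2\rho/m$. Applying $P_\ell$ to \eqref{null} and using \eqref{P1}, we get
$$\partial_rP_\ell q[w]+\frac m\rho F+\Big(\frac{2m}r-\frac m\rho\Big)P_\ell F=-P_\ell(Ag).$$
For $r\le\rho$, the coefficient of $P_\ell F$ is at least $m/r$. By \eqref{P2}, $P_\ell q[w]\le K$ at $r=1$. Let $X<\infty$ be the supremum of $P_\ell q[w]$ on $\R\times[1,\rho]$. By \eqref{g} and the Cauchy--Schwarz inequality, $|P_\ell(Ag)|\le Cm^{-3}r^{-3/2}\sqrt X$. Integrating in $r$ gives $X\le K+Cm^{-3}\sqrt X$, hence $X\le2K$. Integrating once more, we obtain for every $\sigma$
\begin{equation}\label{key}
P_\ell q[w](\sigma,\rho)+\frac m\rho\int_1^\rho F(\sigma,r)\,dr+m\int_1^\rho P_\ell F(\sigma,r)\frac{dr}r\le K+m^{-2}.
\end{equation}
In particular $\EEE(w,\rho)\le2K$. By Lemma \ref{L:Sobolev}, $|w/\rho|^{m+2}\le CKm/\rho\le m^2/(2\rho)$, which improves our assumption. By continuity, $w$ is defined on $[1,R]$, it satisfies $|w|\le rb(r)$, and \eqref{key} holds for all $\rho\in[1,R]$.

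\emph{Step 2: the nonlinear term along light rays.} Let
$$\Phi(\sigma)=m\int_1^RF(\sigma,r)\frac{dr}r,\qquad\Phi^*(\sigma)=\int_{\sigma-2}^{\sigma+2}\Phi.$$
By the second term of \eqref{key}, each dyadic range of $r$ contributes at most $4K$ to $\Phi$. Thus
\begin{equation}\label{Phi}
\sup\Phi+\sup\Phi^*\le CKL.
\end{equation}
Distinguishing the cases $|W|\ge r/2$ and $|W|<r/2$, we see that $|N(r,W)|\le CmF/r+2^{-2m-1}r$. Together with \eqref{g}, this gives
\begin{equation}\label{force}
\int_1^R|N(r,w+h)|(\sigma-r,r)\,dr\le C\Phi(\sigma)+1.
\end{equation}

\emph{Step 3: the low frequencies.} Fix an even $\varphi\in C_0^\infty((-1,1))$ with $\varphi\ge0$ and $\int\varphi=1$. We denote by a bar the convolution with $\varphi$ in $t$, or equivalently in $\sigma$. We prove
\begin{equation}\label{low}
q[\bar w](\sigma,R)\le C\big(1+KL\,\Phi^*(\sigma)\big).
\end{equation}
For $1\le r\le2$ we have $|w|\le4$, so that $\bar w$, $\partial_t\bar w$ and $\partial_t^2\bar w$ are bounded by $C$. By Taylor's formula and \eqref{side},
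$$\partial_r\bar w(t,1)=\bar w(t,2)-\bar w(t,1)-\int_1^2(2-r)\Big(\partial_t^2\bar w-\overline{N(r,w+h)}\Big)(t,r)\,dr.$$
For $t=\sigma-1$, the last term involves only light rays with parameter in $[\sigma-1,\sigma+2]$. By \eqref{force}, $|\bar A(\sigma,1)|\le C(1+\Phi^*(\sigma))$. Using the equation $\partial_rA=-N(r,w+h)$ and \eqref{force} again, we deduce
\begin{equation}\label{Abar}
|\bar A(\sigma,r)|\le C(1+\Phi^*(\sigma)),\qquad1\le r\le R.
\end{equation}
In view of \eqref{Phi}, this gives the bound \eqref{low} for the term $\frac12\bar A^2$.

We turn to the term $F(R,\bar W(\sigma,R))$. If $|\bar W(\sigma,R)|<R/2$, it is at most $R^22^{-2m-2}\le1$. Assume that $|\bar W(\sigma,R)|\ge R/2$. By \eqref{Abar} for $\check w$, and \eqref{Phi},
$$|\partial_r\bar W|=|(\partial_r-\partial_t)\bar w|\le H:=CKL,$$
and we may assume $H\ge1$. For $R-\frac R{mH}\le r\le R$, it follows that $|\bar W(\sigma,r)|\ge(1-\frac2m)|\bar W(\sigma,R)|$, and therefore $F(r,\bar W(\sigma,r))\ge cF(R,\bar W(\sigma,R))$. By Jensen's inequality,
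$$C\Phi^*(\sigma)\ge\bar\Phi(\sigma)\ge m\int_{R-\frac R{mH}}^RF(r,\bar W(\sigma,r))\frac{dr}r\ge\frac cHF(R,\bar W(\sigma,R)).$$
This completes the proof of \eqref{low}.

\emph{Step 4: the dichotomy.} Let $\ell=2R/m=2m^9$ and $\Lambda=P_\ell\Phi$. By \eqref{P1} and \eqref{Phi}, $|\Lambda'|\le m^{-8}$. Hence $P_\ell\Phi^*\le4\Lambda+Cm^{-8}$, and \eqref{low} gives, with an absolute constant $C_1\ge1$,
\begin{equation}\label{alt1}
P_\ell q[\bar w](\sigma,R)\le C_1\big(1+KL\,\Lambda(\sigma)\big).
\end{equation}
On the other hand, the third term of \eqref{key} with $\rho=R$ is exactly $\Lambda(\sigma)$. By convexity, $q[\bar w]\le\overline{q[w]}$. Taking the convolution of \eqref{key} with $\varphi$, we get
\begin{equation}\label{alt2}
P_\ell q[\bar w](\sigma,R)\le K+2m^{-2}-\Lambda(\sigma).
\end{equation}
We now fix $K=4C_1$. We use \eqref{alt1} if $\Lambda(\sigma)\le1/(KL)$, and \eqref{alt2} otherwise. Since $L=\log m$, we obtain for large $m$
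$$P_\ell q[\bar w](\sigma,R)\le\max\Big(\frac K2,\ K+\frac2{m^2}-\frac1{KL}\Big)\le K\Big(1-\frac{20L}m\Big)\le KR^{-2\kappa}.$$
The same bound holds for $\check w$. Thus $\EEE(\bar w,R)\le KR^{-2\kappa}$.

\emph{Step 5: the high frequencies.} Let $f=f_+(t+r)+f_-(t-r)$ be the free wave with the same data as $w$ at $r=R$, and let $h'=f-\bar f$. Then $w-h'$ and $\bar w$ have the same data at $r=R$, so that $\EEE(w-h',R)\le KR^{-2\kappa}$.

It remains to bound $h'$. We have $2f_+'=A(\cdot,R)$. By \eqref{Phi} and \eqref{force}, $|A(\cdot,R)-A(\cdot,1)|\le CKL$. By \eqref{P2},
$$|f_+-\bar f_+|(\sigma)\le\int_{\sigma-1}^{\sigma+1}|A(y,1)|\,dy+CKL\le CKL.$$
The same holds for $f_-$ by symmetry. Hence $|h'|\le CKL\le m$.
\end{proof}

\begin{proposition}\label{P:side}
Let $m\ge m_0$. Let $v$ be the solution of \eqref{side} with $h=0$ and data at $r=\rho$ such that $\rho^{2\kappa}\EEE(v,\rho)\le K$. Then $v$ is defined for all $r\ge\rho$, and $|v|\le2r^{1-\kappa}$.
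\end{proposition}

\begin{proof}
By scaling we can assume $\rho=1$. We prove by induction on $j\ge0$ that $v$ is defined up to $r=R^j$, and that there is a free wave $h_j$ with
$$|h_j|\le\eta,\qquad\EEE(v_{R^j}-h_j,1)\le K.$$
For $j=0$ we take $h_0=0$. Assume the claim at rank $j$, and apply Lemma \ref{L:step} to $w=v_{R^j}-h_j$. Since $R^\kappa=m^{10/m}$, we obtain, increasing $m_0$ if necessary,
\begin{equation}\label{onestep}
|v_{R^j}(t,r)|\le\big(m^{\frac2{m+2}}+\eta\big)r\le2r^{1-\kappa},\qquad1\le r\le R.
\end{equation}
Let $h_{j+1}=(h_j+h')_R$. Then $|h_{j+1}|\le R^{\kappa-1}(\eta+m)\le\eta$, and
$$\EEE(v_{R^{j+1}}-h_{j+1},1)=R^{2\kappa}\EEE(w-h',R)\le K.$$
This closes the induction. The bound on $v$ follows from \eqref{onestep} and scaling.
\end{proof}

\subsection{Proof of Theorem \ref{T:universal}}
Let $r_0>0$ and $J=[t_0-r_0,t_0+r_0]\subset I$. Let $G=|a(t_0)|+n_{J\times\R}\in L^m(\R)$. By \eqref{rep}, for $t\in J$ and $\rho>0$,
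$$|(\partial_r\pm\partial_t)v(t,\rho)|\le G(t\pm\rho),\qquad|u(t,\rho)|\le\TTT G(t,\rho).$$
Extend the data $(v,\partial_rv)(\cdot,\rho)$ from $J$ to $\R$, taking $v$ continuous and constant on each side of $J$, and $\partial_rv=0$ outside $J$. Let $\tilde v$ be the corresponding solution of \eqref{side} with $h=0$. Let $\omega(\rho)$ be the supremum of the $L^m$ norms of $G$ on intervals of length $2\rho$, so that $\omega(\rho)\to0$ as $\rho\to0$. By H\"older's inequality,
$$\rho^{2\kappa}\EEE(\tilde v,\rho)\lesssim\omega(\rho)^2+\omega(\rho)^{2m+2}.$$
Thus Proposition \ref{P:side} applies to $\tilde v$ for some small $\rho<r_0$. By \eqref{char} and uniqueness, $v=\tilde v$ in the triangle $\{r\ge\rho,\ |t-t_0|\le r_0-r\}$. Hence $|v(t_0,r_0)|\le2r_0^{1-\kappa}$, which is \eqref{universal}. \qed

\section{Classification of global solutions}\label{S:global}

In this section $m>2$ is arbitrary, except in Subsection \ref{SS:main}.

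\subsection{Rigidity}
Let $\Gamma=\{(t,r):r>0,\ |t|\le r\}$. Fix $\eps_2>0$ such that $m(2m+1)\eps_2^{2m}<1$.

\begin{proposition}\label{P:rigidity}
Let $V$ be a continuous function on $\Gamma$ such that $|V|\le C_*r^{1-\kappa}$ for some $C_*$, and $|V|\le\eps_2r^{1-\kappa}$ for $r\ge1$. Assume that, for both signs and in the interior of $\Gamma$,
\begin{equation}\label{norad}
(\partial_r\pm\partial_t)V(t,r)=\int_r^\infty N\big(s,V(t\mp(s-r),s)\big)\,ds.
\end{equation}
Then $V\equiv0$.
\end{proposition}

\begin{proof}
\emph{Step 1: $V$ is stationary.} By \eqref{norad}, $V$ is $C^1$ in the interior of $\Gamma$, and $r^\kappa|\nabla V|$ is bounded. Let $\nu(r)=\sup_{|t|<r}|\partial_tV(t,r)|$. Subtract the two identities \eqref{norad} and use the mean value theorem in $t$. This gives
$$\nu(r)\le(2m+1)\int_r^\infty\gamma(s)^{2m}\nu(s)\frac{ds}s,$$
where $\gamma(s)=\eps_2$ for $s\ge1$ and $\gamma(s)=C_*$ for $s<1$. Therefore
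$$\sup_{r\ge1}r^\kappa\nu(r)\le m(2m+1)\eps_2^{2m}\sup_{r\ge1}r^\kappa\nu(r),$$
and $\nu=0$ on $[1,\infty)$. By Gr\"onwall's lemma, $\nu=0$ on $(0,\infty)$.

\emph{Step 2: the ODE.} Write $V=r^{1-\kappa}\zeta(\log r)$. Then $\zeta$ and $\zeta'$ are bounded on $\R$, and
$$\zeta''+(1-2\kappa)\zeta'-\kappa(1-\kappa)\zeta+|\zeta|^{2m}\zeta=0.$$
The bounded function
$$\mathcal H=\tfrac12\zeta'^2-\tfrac{\kappa(1-\kappa)}2\zeta^2+\tfrac1{2m+2}|\zeta|^{2m+2}$$
satisfies $\mathcal H'=-(1-2\kappa)\zeta'^2$, and $1-2\kappa>0$. Thus $\zeta'\in L^2(\R)$. Since $\zeta''$ and $\zeta'''$ are bounded, $\zeta'$ and $\zeta''$ tend to $0$ at $\pm\infty$. Hence $\zeta$ converges at $\pm\infty$ to an equilibrium, that is to $0$ or to a solution of $|\zeta|^{2m}=\kappa(1-\kappa)$. All equilibria satisfy $\mathcal H\le0$.

Since $\eps_2^{2m}<\kappa(1-\kappa)$, the limit at $+\infty$ is $0$. We obtain $\mathcal H(-\infty)\le0=\mathcal H(+\infty)$. As $\mathcal H$ is nonincreasing, it is constant. So $\zeta'\equiv0$, and $\zeta\equiv0$.
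\end{proof}

\subsection{Smallness at large scales}
The next lemma does not use \eqref{typeI}.

\begin{lemma}\label{L:large}
Let $u$ be a solution of \eqref{NLW} with $T_+(u)=+\infty$, and $v=ru$. Then
\begin{equation}\label{avg}
\lim_{T\to\infty}\int_0^2\int_0^5|\nabla_{t,r}v_T|^2\,dr\,dt=0,
\end{equation}
and, for every $c\in(0,1)$,
\begin{equation}\label{far}
\lim_{\rho\to\infty}\ \sup\big\{r^\kappa|u(t,r)|:\ t\ge0,\ r\ge\max(ct,\rho)\big\}=0.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: outside the light cone.} We first prove
\begin{equation}\label{ext}
\lim_{\rho\to\infty}\ \sup\big\{r^\kappa|u(t,r)|:\ t\ge0,\ r\ge t+\rho\big\}=0.
\end{equation}
Let $\theta(T)$ be this supremum restricted to $t\le T$, and
$$\delta_\rho=\sup_{r\ge\rho}r^\kappa|u_0(r)|+\|ru_1\|_{L^m(\rho,\infty)},$$
so that $\delta_\rho\to0$. By d'Alembert's formula, for $t\le T$ and $r\ge t+\rho$,
$$|v(t,r)|\lesssim\delta_\rho r^{1-\kappa}+\theta(T)^{2m+1}\int_0^t\int_{r-t+\tau}^\infty s^{-1-\kappa}\,ds\,d\tau\lesssim\big(\delta_\rho+\theta(T)^{2m+1}\big)r^{1-\kappa}.$$
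A continuity argument gives $\theta(T)\lesssim\delta_\rho$ for large $\rho$, and \eqref{ext} follows.

\emph{Step 2: the concavity argument.} Here $o(1)$ refers to the limit $T\to\infty$. The function $T^\kappa a(0,T\sigma)$ is bounded in $L^m$, and tends to $0$ in $L^m$ outside any neighborhood of $\sigma=0$. Since $m>2$, the derivatives $\nabla_{t,r}v_T(0)$ tend to $0$ in $L^2_{\rm loc}(\R)$. The light rays issued backward from $[0,4]\times[5,6]$ stay in $\{r\ge t+1\}$. By \eqref{rep} and \eqref{ext}, it follows that
$$\sup_{0\le t\le4}\Big(\|v_T(t)\|_{L^\infty(5,6)}+\|\nabla_{t,r}v_T(t)\|_{L^2(5,6)}\Big)=o(1).$$
Let $\chi(r)$ be smooth, equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$, and let $w=\chi v_T$. Then $\partial_t^2w-\partial_r^2w=N(r,w)+g$, where $g$ is supported in $5\le r\le6$ and $\|g(t)\|_{L^2}=o(1)$ uniformly on $[0,4]$. Set
$$E(t)=\int_0^\infty\Big(\tfrac12|\nabla_{t,r}w|^2-F(r,w)\Big)dr,\qquad y(t)=\int_0^\infty w^2\,dr.$$
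Since $N(r,w)\in L^1((0,4),L^2)$, the following computations are justified. We have $E'=\int g\,\partial_tw$, and thus $E(t)\le o(1)$ on $[0,4]$. Moreover,
$$y''=(2m+4)\|\partial_tw\|_{L^2}^2+2m\|\partial_rw\|_{L^2}^2-(4m+4)E+2\int gw.$$
Hence there is a positive $\delta=o(1)$ such that $y(0)+|y'(0)|\le\delta$ and
\begin{equation}\label{virial}
y''\ge(2m+4)\|\partial_tw\|_{L^2}^2+2m\|\partial_rw\|_{L^2}^2-\delta\quad\text{on }[0,4].
\end{equation}
Since $w(t,0)=0$, we have $y\le18\|\partial_rw\|_{L^2}^2$. Thus, when $y\ge18\delta$, \eqref{virial} and the Cauchy--Schwarz inequality give $y''>0$ and $yy''\ge\frac{m+2}2y'^2$.

Assume that $y(t_*)>18\delta$ for some $t_*\le3$, and let $t_1$ be the last time before $t_*$ such that $y(t_1)=18\delta$. Then $y$ is increasing on $[t_1,4]$, and $y^{-m/2}$ is concave and positive on this interval. Therefore $y(t_*)^{-m/2}\ge\frac14(18\delta)^{-m/2}$. In all cases, $y\le72\delta$ on $[0,3]$. Multiplying \eqref{virial} by $(3-t)^2$ and integrating by parts on $[0,3]$, we obtain \eqref{avg}.

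\emph{Step 3: proof of \eqref{far}.} The region $r\ge2t$ is covered by \eqref{ext}. It remains to show that $v_T(1,r)\to0$ uniformly for $c\le r\le2$. By \eqref{avg}, there is $s_T\in[1-\frac c2,1]$ such that $\nabla_{t,r}v_T(s_T)\to0$ in $L^2(0,5)$. Then $v_T(s_T)\to0$ uniformly on $[0,5]$. The backward triangle with vertex $(1,r)$ and base at time $s_T$ is contained in $\{\frac c2\le r\le\frac52\}$, where $|N(r,v_T)|\le(2/c)^{2m}|v_T|^{2m+1}$. We conclude by d'Alembert's formula and a continuity argument.
\end{proof}

\subsection{Proof of Theorem \ref{T:criterion}}
Let $\eps=\min(\eps_1,\eps_2)$, where $\eps_1$ is given by Lemma \ref{L:cone}.

\emph{Step 1. Choice of a time.} Let $T_n\to\infty$ and $v^n=v_{T_n}$. By \eqref{avg}, there is $\rho_n\in[\frac1{16},\frac18]$ such that
$$\delta_n:=\int_0^2|\nabla_{t,r}v^n(t,\rho_n)|^2\,dt\longrightarrow0.$$
Let $\alpha_n^\pm(\sigma)=(\partial_r\pm\partial_t)v^n(\sigma\mp\rho_n,\rho_n)$ for $\sigma\in[\frac12,\frac32]$, and $\alpha_n^\pm=0$ elsewhere. By the weak $L^1$ maximal inequality, there is $t_n\in[\frac34,\frac54]$ such that
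\begin{equation}\label{good}
M\big(|\alpha_n^+|^2+|\alpha_n^-|^2\big)(t_n)\lesssim\delta_n.
\end{equation}
We claim that for large $n$,
\begin{equation}\label{claim}
|v^n(t,r)|\le\eps r^{1-\kappa}\qquad\text{for }t\ge0,\ r\ge|t-t_n|.
\end{equation}
Given \eqref{claim}, Lemma \ref{L:cone} applies to $u$ with $t_0=T_nt_n$ and $n$ large. It shows that $u\in S([0,\infty))$ and that $u$ scatters.

\emph{Step 2. Proof of \eqref{claim}.} Assume that \eqref{claim} fails along a subsequence. By \eqref{far}, for any fixed $c>0$, the function $r^{\kappa-1}v^n$ tends to $0$ uniformly on $\{t\ge0,\ r\ge\max(|t-t_n|,c)\}$. Hence there is a largest $\lambda_n>0$ such that
$$\max\big\{|v^n(t,\lambda_n)|:\ t\ge0,\ |t-t_n|\le\lambda_n\big\}=\eps\lambda_n^{1-\kappa},$$
and $\lambda_n\to0$. On $\Gamma\cap\{r\le\rho_n/\lambda_n\}$, define
$$V_n(t,r)=\lambda_n^{\kappa-1}v^n(t_n+\lambda_nt,\lambda_nr).$$
In the original variables this set is contained in $\{r\le t\}$, so that $|V_n|\le C_*r^{1-\kappa}$ by \eqref{typeI}. By the definition of $\lambda_n$, we have $|V_n|\le\eps r^{1-\kappa}$ for $r\ge1$, and $\max_{|t|\le1}|V_n(t,1)|=\eps$. By \eqref{char},
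\begin{equation}\label{Vn}
(\partial_r\pm\partial_t)V_n(t,r)=\beta_n^\pm(t\pm r)+\int_r^{\rho_n/\lambda_n}N\big(s,V_n(t\mp(s-r),s)\big)\,ds,
\end{equation}
where $\beta_n^\pm(\sigma)=\lambda_n^\kappa\alpha_n^\pm(t_n+\lambda_n\sigma)$.

By \eqref{good}, $\beta_n^\pm\to0$ in $L^2_{\rm loc}(\R)$. The integrand in \eqref{Vn} is bounded by $C_*^{2m+1}s^{-1-\kappa}$. Thus $V_n$ is the sum of $\frac12\int_0^{t+r}\beta_n^+-\frac12\int_0^{t-r}\beta_n^-$, which tends to $0$ locally uniformly, and of a function whose gradient is $O(r^{-\kappa})$ uniformly in $n$. Extracting a subsequence, $V_n$ converges uniformly on compact subsets of $\Gamma$ to a function $V$. By dominated convergence, $V$ satisfies \eqref{norad}. Proposition \ref{P:rigidity} gives $V\equiv0$, which contradicts $\max_{|t|\le1}|V(t,1)|=\eps$. \qed

\subsection{Proof of Theorem \ref{T:main}}\label{SS:main}
Let $m\ge m_0$ and $T_+(u)=+\infty$. If $|x|\le t$, then $[t-|x|,t+|x|]\subset[0,\infty)$. By Theorem \ref{T:universal}, \eqref{typeI} holds with $C_*\le2$. By Theorem \ref{T:criterion} and its proof, $u$ scatters in $\LLL$ and $u\in S([0,\infty))$. By Proposition \ref{P:Cauchy}(b), we also have $u\in L^{4m}([0,\infty)\times\R^3)$.

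Now let $\tilde u$ be a radial, forward global solution in $\HHH$. We recall from \cite[Section 2.1]{DR17} that $(\tilde u,\partial_t\tilde u)$ is continuous in $\HHH$, that $\tilde u\in L^{4m}(J\times\R^3)$ for compact $J$, and that $\tilde u$ scatters in $\HHH$ if $\tilde u\in L^{4m}([0,\infty)\times\R^3)$. Let $u$ be the solution in $\LLL$ with the same data. In a backward light cone, on a time slab at whose initial time the two solutions agree, the $L^4$--$L^{4/3}$ Strichartz estimate gives
$$\|u-\tilde u\|_{L^4}\lesssim\big(\|u\|_{L^{4m}}^{2m}+\|\tilde u\|_{L^{4m}}^{2m}\big)\|u-\tilde u\|_{L^4}.$$
Taking short slabs, we see that $u=\tilde u$ on $[0,T_+(u))$. By Proposition \ref{P:Cauchy}(a) and (c), $T_+(u)=+\infty$. The first part of the proof then shows that $\tilde u\in L^{4m}([0,\infty)\times\R^3)$, so $\tilde u$ scatters in $\HHH$. The statements for negative times follow by time reversal. \qed

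\section{The threshold for scattering}\label{S:further}

We prove Corollary \ref{C:threshold}. By Subsection \ref{SS:main}, every solution with data in $\mathcal G$ belongs to $S([0,\infty))$. The stability property stated after Proposition \ref{P:Cauchy} shows that $\mathcal G$ is open. It contains $0$, and it is not the whole space, because of ODE blow-up and finite speed of propagation. Since $\LLL$ is connected, $\partial\mathcal G$ is not empty.

Let $u$ be a solution with data in $\partial\mathcal G$. Since $\mathcal G$ is open, $T_+(u)<\infty$. Let $u^n$ be forward global solutions whose data converge to those of $u$. By Theorem \ref{T:universal}, $|u^n(t,x)|\le2|x|^{-1/m}$ for $0<|x|\le t$. For each $t\in[0,T_+(u))$, stability gives $\vec u^{\,n}(t)\to\vec u(t)$ in $\LLL$. By \eqref{rep}, $u^n(t,x)\to u(t,x)$ for $x\ne0$, and the bound passes to the limit. \qed

\begin{thebibliography}{99}
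\bibitem{BCT04} P. Bizo\'n, T. Chmaj and Z. Tabor, On blowup for semilinear wave equations with a focusing nonlinearity. \emph{Nonlinearity} 17 (2004).
\bibitem{BM19} P. Bizo\'n and M. Maliborski, Dynamics at the threshold for blowup for supercritical wave equations outside a ball. arXiv:1909.01626.
\bibitem{B98} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \emph{Int. Math. Res. Not.} (1998).
\bibitem{CFG08} X. Chen, M. Fila and J.-S. Guo, Boundedness of global solutions of a supercritical parabolic equation. \emph{Nonlinear Anal.} 68 (2008).
\bibitem{DKM14} T. Duyckaerts, C. Kenig and F. Merle, Scattering for radial, bounded solutions of focusing supercritical wave equations. \emph{Int. Math. Res. Not.} (2014). arXiv:1208.2158.
\bibitem{DR17} T. Duyckaerts and T. Roy, Blow-up of the critical Sobolev norm for nonscattering radial solutions of supercritical wave equations on $\R^3$. \emph{Commun. Math. Sci.} 15 (2017). arXiv:1506.00788.
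\bibitem{DY18} T. Duyckaerts and J. Yang, Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations. \emph{Anal. PDE} 11 (2018). arXiv:1703.05168.
\bibitem{DY21} T. Duyckaerts and J. Yang, Scattering to a stationary solution for the superquintic radial wave equation outside an obstacle. \emph{Ann. Inst. Fourier} 71 (2021).
\bibitem{DY24} T. Duyckaerts and J. Yang, Center stable manifolds for the radial semi-linear wave equation outside a ball. arXiv:2401.12581.
\bibitem{JL73} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources. \emph{Arch. Rational Mech. Anal.} 49 (1973).
\bibitem{KS17} J. Krieger and W. Schlag, Large global solutions for energy supercritical nonlinear wave equations on $\R^{3+1}$. \emph{J. Anal. Math.} 133 (2017).
\bibitem{L74} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$. \emph{Trans. Amer. Math. Soc.} 192 (1974).
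\bibitem{MM09} H. Matano and F. Merle, Classification of type I and type II behaviors for a supercritical nonlinear heat equation. \emph{J. Funct. Anal.} 256 (2009).
\bibitem{Shen18} R. Shen, Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory. arXiv:1808.08656.
\bibitem{So17} P. Souplet, Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\R^n$. \emph{J. Funct. Anal.} 272 (2017).
\bibitem{T09} T. Tao, The high exponent limit $p\to\infty$ for the one-dimensional nonlinear wave equation. \emph{Anal. PDE} 2 (2009).
\bibitem{Z93} E. Zuazua, Exact controllability for semilinear wave equations in one space dimension. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).
\end{thebibliography}

\end{document}
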